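\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{hyp*}{Hyp(S)}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
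\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\ur}{\mathrm{ur}}

\title[Zeta elements at non-ordinary primes]{Zeta elements for characters over an imaginary biquadratic field at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be an imaginary biquadratic field and $p$ an odd prime unramified in $F$. We prove an integral and equivariant main conjecture over the $\Z_p^3$-extension of $F$, with no condition on the character. The prime need not be ordinary. The proof applies to every finite extension of an imaginary quadratic field $K$ in which an unramified prime of $K$ above $p$ splits completely.
\end{abstract}

\maketitle

\section{Introduction}
Throughout, $p$ is an odd prime and $\overline\Q$ is regarded as a subfield of both $\C$ and $\C_p$. We write $W$ for the Witt ring of $\overline{\mathbb F}_p$. Let $K$ be an imaginary quadratic field, $\fp$ its prime determined by $K\subset\C_p$, and $k=K_\fp$. Let $F/K$ be an extension of degree $n$, let $F_\infty$ be the composite of the $\Z_p$-extensions of $F$, and put $G=\Gal(F_\infty/F)$. Our main example is a biquadratic field $F$, for which $G\cong\Z_p^3$.

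For such a field, Lamplugh \cite{Lam} bounds the $\theta$-part of a classical Iwasawa module by a three variable $p$-adic $L$-function. He assumes that $p\geq5$ splits completely in $F$, and that $\theta$ is built from characters of the two imaginary quadratic subfields, subject to further conditions. We shall prove an equality, for every $\theta$, and at primes where the CM type is not ordinary. Our only assumption is the following.

\begin{hyp*} The prime $p$ is unramified in $K$, and $\fp$ splits completely in $F/K$.\end{hyp*}

If $F$ is biquadratic and $p$ is unramified in $F$, this holds whenever $p$ is inert in $K$, that is, whenever the CM type induced from $K$ is not ordinary. It always holds for at least one of the two choices of $K$.

Let $F'/F$ be a finite abelian extension. Put $F'_\infty=F'F_\infty$ and $\Lambda=W[[\Gal(F'_\infty/F)]]$, and let $\Psi:G_F\to\Lambda^\times$ be the tautological character. Let $S$ be a finite set of primes containing those above $p$ and those ramified in $F'$. A Hecke character $\rho$ of $F$ has \emph{weight} $j$ if $\rho((\alpha))=\N_{F/K}(\alpha)^j$ whenever $\alpha\equiv1$ modulo the conductor. For such a character, the Coates--Wiles homomorphisms at the $n$ primes above $\fp$ give a tuple $\delta_\rho$ of local cohomology classes. These classes, the pairing below and the complex period $\Omega$ are defined in section \ref{secnot}.

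\begin{theorem}\label{thm1}
Assume $Hyp(S)$. The $\Lambda$-module $\det_\Lambda^{-1}R\Gamma(\cO_{F,S},\Lambda(\Psi^{-1})(1))$ has a unique basis $\bz$ such that
$$\langle\bz,\delta_\rho\rangle=(j-1)!^{\,n}\,\frac{L_S(\rho^{-1},0)}{\Omega^{nj}}$$
for every Hecke character $\rho$ of weight $j\geq1$ whose Galois character factors through $\Gal(F'_\infty/F)$.
\end{theorem}

This is the form of the main conjecture proposed by Kato \cite{Kato}. By uniqueness, the elements $\bz$ satisfy the relations of an Euler system of rank $n$ as $F'$ runs over all abelian extensions of $F$.

To obtain a classical statement, let $\theta$ be a character of $G_F$ of finite order prime to $p$. Let $F'$ be the field it cuts out, take $S$ minimal, and put $\Lambda_\theta=W[[G]]$. Let $X$ be the $\theta$-part of the Galois group of the maximal abelian pro-$p$ extension of $F'_\infty$ unramified outside $\fp$. For $v\mid\fp$, let $U_v$ be the $\theta$-part of the inverse limit of the semi-local principal units above $v$. Both are taken with scalars in $W$, and $U_v$ has rank $[k:\Q_p]$. Given homomorphisms $\lambda_v:U_v\to\Lambda_\theta$ with pseudo-null cokernel, let $X_\lambda$ be the quotient of $X$ by the images of the modules $\ker\lambda_v$. We give a non-torsion module the characteristic ideal $0$.

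\begin{theorem}\label{thm2}
Assume $Hyp(S)$. For every $\theta$ and $\lambda$ as above,
$$\mathrm{ch}\,X_\lambda=\langle\bz,\lambda\rangle\Lambda_\theta .$$
This ideal is non-zero if, at some $\rho$ with $L_S(\rho^{-1},0)\neq0$, each $\lambda_v$ specialises to a non-zero multiple of $\delta_{\rho,v}$. If $p$ splits in $K$, then $X$ is torsion and $\mathrm{ch}\,X$ is generated by the Katz $p$-adic $L$-function.
\end{theorem}

The last assertion concerns the module studied in \cite{Lam}. We include it because it needs no extra work, but our interest is in the inert case.

For characters coming from $K$, results of this kind follow from the theory of elliptic units, by work of Rubin \cite{Ru} and Johnson-Leung--Kings \cite{JLK}. For CM fields and ordinary primes, one divisibility is known under some hypotheses by Hsieh \cite{Hs}, as completed in \cite{BHTY}. Do \cite{Do} treats certain self-dual characters of biquadratic fields at completely split primes. At non-ordinary primes, Kings and Sprang \cite{KS2} have constructed locally analytic $p$-adic $L$-functions, and B\"uy\"ukboduk \cite{Buy} has obtained main conjectures conditional on the Rubin--Stark conjecture and on a conjectural reciprocity law. We know of no earlier unconditional main conjecture in this case for general characters.

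The proof runs as follows. An Eisenstein class gives $p$-adic $L$-functions and their derivatives in tamely ramified directions. At the trivial character of any extension of $K$ we compute these derivatives as regulators. By factorising the regulators into irreducible polynomials, we deduce that at every character of finite order the derivatives are proportional to regulators. A local density theorem transports this proportionality to the Iwasawa algebra; this is the step which is special to inert primes. Suitable auxiliary primes then show that the factor of proportionality is integral, and the formula at the trivial character shows that it is a unit.

Several ideas are borrowed. The Eisenstein class is a case of that of Kings and Sprang \cite{KS1}, and we single it out by trace maps, as in \cite{SV}. The cocycles which give the derivatives are those of Spie\ss\ and Dasgupta--Spie\ss\ \cite{DS}. The formula at the trivial character is an analogue of Colmez's residue formula \cite{Co1}, refined in the manner of Gross, Darmon and Mazur--Rubin \cite{MR}. The auxiliary primes go back to Kolyvagin, and their use along an ultrafilter appears in \cite{Sw}. Turning a divisibility into an equality by a class number formula is classical, see \cite{Ru}.

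We do not treat $p=2$, or primes for which $Hyp(S)$ fails, and we prove the interpolation formula only for the infinity types above. We also do not compare the normalisation of the Katz function with that of the Rankin--Selberg function in \cite{Lam}.

\section{Notation and Preliminaries}\label{secnot}
\subsection{Algebraic Hecke characters}
Reciprocity maps send uniformisers to arithmetic Frobenius elements, and we identify Galois characters with id\`ele class characters. The letter $M$ denotes a finite extension of $K$, with class number $h_M$ and with $w_M$ roots of unity. We put $M_\fp=M\otimes_Kk$. A Hecke character $\rho$ of $M$ of weight $j$ has smooth local components $\rho_w$, with $\prod_w\rho_w(\alpha)=\N_{M/K}(\alpha)^j$. Its Galois character has components $\rho_w$ for $w\nmid\fp$, and $\rho_\fp\N_{M/K}^{-j}$ on $M_\fp^\times$. In Euler factors, $\rho^{-1}(w)$ means $0$ if $\rho$ is ramified at $w$.

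Let $q=\N\fp$. We define a character $\eta$ of $K$ by $\eta(\fa)=\alpha^{w_K(q-1)}$, where $\fa^{h_K}=(\alpha)$. It has positive weight and trivial conductor, and its Galois character takes values in $1+p\cO_k$. We also write $\eta$ for $\eta\circ\N_{M/K}$. It is non-trivial on $G_{M(\mu_{p^\infty})}$. Ray class fields of $K$ are denoted by $K(\mathfrak f)$.

\begin{lemma}\label{glob}
Let $V$ be a finite set of primes of $M$ containing those above $p$, and let $\phi_v:M_v^\times\to\Z/p^m$ be homomorphisms for $v\in V$. Let $M'/M$ be finite abelian, let $\tau\in G_{M(\mu_{p^\infty})}$, and put $e=\#\mu_{p^\infty}(M)$. There is a homomorphism $G_M\to\Z/p^m$ with components $e\phi_v$ at $V$, unramified outside $V\cup T$, where $T$ consists of primes with Frobenius $\tau$ in $M'$. The set $T$ may be taken to avoid any finite set, and to have size bounded in terms of $M$ and $\#V$.
\end{lemma}
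\begin{proof}
We may assume $\mu_{p^m}\subset M'$. Let $J\subset M^\times/p^m$ be the group of classes whose valuations outside $V$ are divisible by $p^m$. It has a bounded number of generators. By class field theory it suffices to write $e\sum\phi_v$, as a character of $J$, as a combination of power residue symbols at primes of the required kind. By the Cebotarev theorem, a class killed by all these symbols lies in $H^1(M'/M,\mu_{p^m})$, which is killed by $e$. So the symbols generate a group containing $e\,\Hom(J,\Z/p^m)$. By Nakayama's lemma a bounded number of them suffice.
\end{proof}

\subsection{Coleman power series}
Choose an elliptic curve $E$ over $W\cap\overline\Q$ with complex multiplication by $\cO_K$, and a basis $dz$ of its differentials, with period lattice $\Omega\cO_K$. Over $W$ we identify $\widehat E$ with the Lubin--Tate group of $k$ for which $[p](X)=pX+X^q$. The uniformisation identifies its torsion with $k/\cO_k$. Non-zero elements $a\in\cO_k$ act on $W[[X]]dz$ by the trace maps $a_*$.

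Let $\mathcal U$ be the inverse limit of the principal units of the finite abelian extensions of $k$. It is the Galois group of the maximal abelian pro-$p$ extension of $k^{\mathrm{ab}}$. So for $\Psi:G_k\to R^\times$ there is a restriction map
\begin{equation}\label{res}
H^1(k,R(\Psi))\to\Hom_{G_k}(\mathcal U,R(\Psi)),
\end{equation}
which is bijective if $R$ is a field and $\Psi\neq1$.

Suppose that $R$ is a $W$-algebra killed by a power of $p$ and that $\Psi$ has open kernel. Choose $l$ with $\Psi(p)^l=1$, and let $k_l/k$ be unramified of degree $l$. An element $u\in\mathcal U$ has a Coleman series $g_u\in\cO_{k_l}[[X]]$ \cite[I.2]{dS}, and we put
$$\Col(u)=\sum_{i\bmod l}\Psi(p)^{-i}\,d\log(\Fr^ig_u)\in R[[X]]dz.$$
This map carries the Galois action of $a\in\cO_k\setminus0$ to $a_*$. The next lemma is a form of a result of Schneider and Venjakob \cite{ScV}.

\begin{lemma}\label{coleman}
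The operator $p_*-\Psi(p)$ on $R[[X]]dz$ has a continuous right inverse. Composition with $\Col$ identifies the continuous $R$-linear forms on its kernel which are $\Psi$-equivariant under $\cO_k^\times$ with $\Hom_{G_k}(\mathcal U,R(\Psi))$.
\end{lemma}
\begin{proof}
Modulo $p$, the operator $p_*$ sends $X^idX/X$ to $X^{i/q}dX/X$, or to $0$ if $q\nmid i$. It therefore has a topologically nilpotent right inverse modulo $p$. This gives the first claim, and shows that the kernel commutes with base change.

Let $\mathcal U_l$ be the limit of the principal units in the Lubin--Tate tower over $k_l$, which is the module of $\Fr^l$-coinvariants of $\mathcal U$. Since $\cO_{k_l}\otimes_{\cO_k}W\cong W[\Z/l]$, it remains to show that $u\mapsto d\log g_u$ maps $\mathcal U_l\otimes_{\Z_p}\cO_k$ isomorphically onto $(\cO_{k_l}[[X]]dX)^{p_*=\Fr}$. Both sides are complete and torsion-free, so we may work modulo $p$. Reduction of Coleman series identifies $\mathcal U_l$ with $1+X\mathbb F_{q^l}[[X]]$, and $d\log$ identifies $\mathcal U_l/p$ with the forms fixed by the Cartier operator $C$. The target becomes the space fixed by $C^{[k:\Q_p]}$. The claim follows by Galois descent.
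\end{proof}

Let $\rho$ be a Hecke character of $F$ of weight $j\geq1$, let $v\mid\fp$, and let $a\geq1$ be at least the conductor exponent of $\rho_v$. Put
$$\delta_{\rho,v}(f\,dz)=\sum_{t\in p^{-a}\cO_k^\times/\cO_k}\rho_v(t)\Big(-\frac d{dz}\Big)^{j-1}f(t).$$
Through $\Col$ and \eqref{res} this defines a class $\delta_{\rho,v}\in H^1(F_v,\rho)$, independent of $a$. If $\chi$ has finite order and is ramified at $v$, the same formula with $j=0$ makes sense. It gives the homomorphism $u\mapsto-\sum_\sigma\chi^{-1}(\sigma)\log\sigma u$, the sum being over the Galois group of the field cut out by $\chi_v$.

\subsection{Determinants}\label{secdet}
Let $R$ be a complete local ring, $\Psi:G_F\to R^\times$ a character unramified outside $S$, and $\mathbb T=R(\Psi^{-1})(1)$. Classes $\lambda_v\in H^1(F_v,R(\Psi))$, for $v\mid\fp$, define by cup product a morphism $\lambda:R\Gamma(\cO_{F,S},\mathbb T)\to R^n[-1]$. After base change to a field, either $\lambda$ is a quasi-isomorphism and induces a linear form $\langle\,\cdot\,,\lambda\rangle$ on $\det^{-1}R\Gamma$, or we put $\langle\,\cdot\,,\lambda\rangle=0$.

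For a prime $\fc\notin S$, let $\cC$ be the fibre of $R\Gamma(\cO_{F,S},\mathbb T)\to R\Gamma(\cO_F/\fc,\mathbb T)$. Its reduction has cohomology only in degrees $1$ and $2$. By the Euler characteristic formula it is therefore represented by a map $d:R^{a+n}\to R^a$. Each $\lambda_v$ is represented by a row vector, and we write $D(\lambda)$ for the determinant of $d$ with these $n$ rows appended. Given a basis $\bz_0$ of $\det^{-1}R\Gamma$, we normalise the bases of $\cC$ so that
\begin{equation}\label{Ddef}
D(\lambda)=(\N\fc-\Psi(\fc))\langle\bz_0,\lambda\rangle .
\end{equation}
Adding a prime $w$ to $S$ multiplies $D$ by $1-\Psi(w)^{-1}$, under the usual identification of determinants.

\section{Construction of the $p$-adic $L$-functions}\label{seccon}
In this section $M/K$ is arbitrary, and $n$ denotes its degree. We index the $K$-embeddings of $M$ by $\sigma$.

\subsection{The Eisenstein class}
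Fix a prime $\fc\nmid p$ of $M$. Let $V\not\ni\fc$ be a finite set of primes containing those above $p$, such that $V'=\{w\in V:w\nmid\fp\}$ generates the class group. Put $\Gamma=\cO_{M,V}^\times$.

For a fractional ideal $\fa$ supported on $V$, let $A_\fa=\fa\otimes_{\cO_K}E$ over $W$, and let $C_\fa$ be the complex of global sections of the Cousin resolution of $\Omega^n_{A_\fa/W}$. Isogenies induce surjective trace maps on these complexes, and $\Gamma$ acts on $\widetilde C=\varprojlim_\fa C_\fa$. By duality, $[p]_*$ acts on $H^i(A_\fa,\Omega^n)$ as $p^{n-i}$. Hence $\widetilde C\simeq W[-n]$.

The cycles $\N\fc\cdot[0]-A_\fa[\fc]$ define an invariant cocycle $\zeta\in\widetilde C^n$ of degree zero. So $\zeta=dy$ for a cochain $y$ in the total complex $C^\bullet(\Gamma,\widetilde C)$, and $y$ is unique up to a coboundary.

Let $\cM_\fa$ be the module of $n$-forms on the formal group of $A_\fa$. It depends only on the $\fp$-part of $\fa$. Put $\cM=\cM_{\cO_M}$ and $\widetilde\cM=\varprojlim\cM_\fa$. The limit $\widehat C$ of the Cousin complexes of the completed local rings at the origin is a resolution of $\widetilde\cM$. Let $\cS$ be the group of $\Z$-valued Schwartz functions on $\prod_{w\in V'}M_w$, and $\cS_0$ the subgroup of those vanishing at $0$. A coset $x+\fa$ determines a torsion point of $A_\fa$ of order prime to $\fp$. Completing at these points and translating to the origin gives an equivariant map $\widetilde C\to\Hom(\cS,\widehat C)$, under which
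\begin{equation}\label{dy}
\zeta\mapsto\big(\Phi\mapsto(\N\fc-1)\Phi(0)[0]\big).
\end{equation}
Thus $y$ defines a class
$$\cE\in H^{n-1}\big(\Gamma,\Hom(\cS_0,\widetilde\cM)\big),$$
compatible with enlarging $V$.

\subsection{Local classes}
Let $R$ be a $W$-algebra killed by a power of $p$, and $\Psi:G_M\to R^\times$ a character with open kernel. For $w\nmid\fp$, let $M_w^\times$ act on the $R$-valued Schwartz functions on $M_w$ by $(a\Phi)(x)=\Psi_w(a)\Phi(a^{-1}x)$. We use three cocycles with values in this module.
\begin{itemize}
\item The cocycle $c_w^\times(a)=(1-a)(\Psi_w1_{\cO_w\setminus0})$, whose values vanish at $0$.
\item For $\Psi_w$ unramified, the cocycle $c_w^\ur$ which is zero on units and takes the value $1_{\cO_w}$ on uniformisers.
\item For $\Psi_w=1$ and a continuous homomorphism $\phi:M_w^\times\to R$, the cocycle $c_w^\phi(a)=(1-a)(\phi1_{\cO_w\setminus0})$, extended by the value $\phi(a)$ at $0$.
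\end{itemize}
Comparing values on a uniformiser, we find that in cohomology
\begin{equation}\label{euler}
c_w^\times=(1-\Psi(w)^{-1})c_w^\ur,\qquad c_w^{\ord}=c_w^\ur .
\end{equation}
Moreover $c_w^\times$ is cohomologous to $a\mapsto(1-a)((\Psi_w-1)1_{\cO_w\setminus0})$. So if $\Psi_w=(1+t)^\phi$ for a nilpotent variable $t$, then $c^\times_w$ is represented by a cocycle of the form
\begin{equation}\label{lead}
t\,c_w^\phi+O(t^2).
\end{equation}

At $\fp$ we use the module $\cS_\fp$ of continuous $W$-linear maps $\widetilde\cM\to R$, with the action of $M_\fp^\times$ twisted by $\Psi$. Suppose there are $g$ primes above $\fp$. A continuous linear form $\epsilon$ on $\cM$ which is $\Psi$-equivariant under the units is an element of $\cS_\fp$ fixed by the units. By inflation from $\Z^g$ it defines a class $c_\fp^\epsilon\in H^g(M_\fp^\times,\cS_\fp)$.

When $M=F$ there are more classes. For a single factor $k$, Lemma \ref{coleman} shows that the element $p\in k^\times$ has no invariants in $\cS_\fp$, and that its coinvariants are the linear forms on $\ker(p_*-\Psi(p))$. Hence $H^1(k^\times,\cS_\fp)=\Hom_{G_k}(\mathcal U,R(\Psi))$. By \eqref{res} and cup product, every tuple $\lambda$ as in section \ref{secdet} gives a class $c_\fp^\lambda$. It equals $c_\fp^\epsilon$ if $\epsilon=\bigotimes\epsilon_v$ and $\lambda_v=\epsilon_v\circ\Col$.

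Now let $S$ contain the primes above $\fp$, the primes where $\Psi$ ramifies, and at least one prime not above $\fp$. Let $Q$ be a set of primes outside $S$ at which $\Psi$ is trivial, with homomorphisms $\phi=(\phi_w)_{w\in Q}$. Take $V\supset S\cup Q$. For $w\in V'$ let $c_w$ be $c_w^\times$ if $w\in S$, $c_w^{\phi_w}$ if $w\in Q$, and $c_w^\ur$ otherwise. Fix a free complement $M^\circ$ to the roots of unity in $M^\times$. Since $\prod_{w\in V}\Psi_w$ is trivial on $\Gamma$, we may define
$$P_S(\Psi;\epsilon,\phi)=\Big(\cE\cup c_\fp^\epsilon\cup\bigcup_{w\in V'}c_w\Big)\cap[\Gamma\cap M^\circ]\in R,$$
and likewise with $\lambda$ in place of $\epsilon$. The fundamental class is determined by a fixed orientation of $\Gamma_0=\cO_M^\times\cap M^\circ$ and the order of the cup product.

Cup product with $c_w^\ur$ amounts to restricting to the kernel of $\ord_w$ and inserting the function $1_{\cO_w}$. So $P_S$ is independent of $V$. It is multilinear in the $\phi_w$ and commutes with base change. By \eqref{euler}, taking $\phi_w=\ord_w$ removes $w$ from $Q$, and enlarging $S$ introduces Euler factors. We extend the definition to complete rings by passing to the limit, and to bounded $\C_p$-valued forms $\epsilon$ by clearing denominators.

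\subsection{Interpolation}
Let $z_\sigma$ be the logarithmic coordinates on $A_\fa$. Put $dz=\bigwedge dz_\sigma$ and $\partial=\prod(-\partial/\partial z_\sigma)$. Let $\rho$ have weight $j\geq1$, and let $\Phi$ be a finitely supported function on $M_\fp/\cO_{M,\fp}$ which transforms under the units by $\rho_\fp$. Put
$$\epsilon_\Phi(f\,dz)=\sum_t\Phi(t)\,\partial^{j-1}f(t),\qquad Z(\Phi)=\int_{M_\fp^\times}\Phi\rho_\fp^{-1}\,d^\times t,$$
where the units have volume $1$. For $\epsilon_\Phi=\bigotimes\delta_{\rho,v}$ we have $Z(\Phi)=1$. The following is essentially contained in \cite{KS1}.

\begin{prop}\label{interp}
For a suitable orientation of $\Gamma_0$,
$$P_S(\rho;\epsilon_\Phi)=w_M(\N\fc-\rho(\fc))\,Z(\Phi)\,(j-1)!^{\,n}\,\Omega^{-nj}L_S(\rho^{-1},0).$$
\end{prop}
\begin{proof}
The cochain $y$ gives a $\Gamma_0$-equivariant class $\cE_\fa$ of degree $n-1$ on $A_\fa\setminus A_\fa[\fc]$, with coefficients in $\Omega^n$. It has residue $\N\fc[0]-A_\fa[\fc]$ and is fixed by $[p]_*$. The eigenvalues of $[p]_*$ on $H^i(A_\fa,\Omega^n)$ differ from $1$ for $i<n$, so over any field of characteristic zero there is exactly one such class. It is thus defined over $\overline\Q$, and we may compute it over $\C$.

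The group $\Gamma_0$ acts freely on $Y=\{y\in\mathbb R_{>0}^n:\prod y_\sigma=1\}$, so equivariant classes are represented by invariant forms on the product with $Y$. Put $|z|^2=\sum y_\sigma|z_\sigma|^2$ and $t_\sigma=y_\sigma|z_\sigma|^2/|z|^2$, and
$$\beta_s=(n-1)!\,|z|^{-2s}\,dt_2\wedge\dots\wedge dt_n\wedge\frac{dz}{\prod z_\sigma}.$$
The form $\beta_0$ is the Bochner--Martinelli kernel. It is smooth and closed away from $z=0$, and has residue $\pm1$ there. Let $B_s$ be $\N\fc$ times the sum of the translates of $\beta_s$ by $\Omega\fa$, minus the sum of the translates by $\Omega\fc^{-1}\fa$. The coefficients of $B_s$ and $s^{-1}dB_s$ are Epstein zeta functions whose poles cancel, because the cycle has degree zero. Hence $B_0$ is closed. It has the required residue up to sign, and $[p]_*B_s=p^{2s}B_s$. So $\pm B_0$ represents $\cE_\fa$.

If all $z_\sigma\neq0$, the $t_\sigma$ identify $Y$ with the open simplex. Therefore
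$$\int_Y\beta_s=c(s)\prod_\sigma z_\sigma^{-1}|z_\sigma|^{-2s/n}\,dz,\qquad c(0)=\pm1.$$
Extend $\Phi$ to the finite ad\`eles by $\rho_w1_{\cO_w^\times}$ at the other primes of $S$, and by $1_{\cO_w}$ outside $S$. All our local classes are inflated from $\Z^V$, and the cokernel of $\Gamma\to\Z^V$ is the class group. So $P_S$ is the sum, over id\`eles $a$ representing the ideal classes, of the integrals over $Y/\Gamma_0$ of $\sum_x\rho(a)\Phi(a^{-1}x)\partial^{j-1}B_0(\Omega x)$. Unfolding, the first lattice contributes $\pm\N\fc\,(j-1)!^n\Omega^{-nj}$ times the value at $s=0$ of
$$\sum_a\sum_{x\in M^\times/\Gamma_0}\rho(a)\Phi(a^{-1}x)\,\N_{M/K}(x)^{-j}\,\N_{M/\Q}(x)^{-s/n}.$$
This value is $w_MZ(\Phi)L_S(\rho^{-1},0)$. For the second lattice, $\N\fc$ is replaced by $\rho(\fc)$.
\end{proof}

\subsection{Variation of the weight}
Let $\fd$ be the different of $M_\fp/k$, and $\mathcal X$ the set of generators of $\fd^{-1}$. Let $\mathcal R$ be the ring of analytic functions on the open polydisc $\widehat A_{\cO_M}\cong\widehat E^n$ over $\C_p$. The Fourier transform of Schneider and Teitelbaum \cite{ST}, applied to each factor, identifies $f\in\mathcal R$ with a locally $k$-analytic distribution $\mu_f$ on $\fd^{-1}$. There is a period $\Omega_0\in\C_p^\times$ such that the point $z$ corresponds to a character equal to $\exp(-\Omega_0\sum x_\sigma z_\sigma)$ near $x=0$. The torsion point $t$ corresponds to $x\mapsto\mathbf e(\mathrm{Tr}\,xt)$, for a fixed character $\mathbf e$ of $k$ of conductor $\cO_k$. Put
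$$\ev_\Psi(f\,dz)=\N\fd^{-1/2}\,\Omega_0^{-n}\int_{\mathcal X}\Psi_\fp(x)^{-1}\N_{M/K}(x)^{-1}\,d\mu_f(x).$$
If $\chi$ has finite order and $s\to0$ $p$-adically, then $\ev_{\chi\eta^s}\to\ev_\chi$ uniformly on $\cM$. Indeed, the integrands converge in a fixed Banach space of locally analytic functions.

Let $\rho$ have weight $j\geq1$. Then $\ev_\rho=\Omega_0^{-nj}\epsilon_\Phi$, where the Fourier transform of $\Phi$ for the self-dual measure is $\rho_\fp^{-1}|\cdot|^{-1}1_{\mathcal X}$. Tate's local functional equation gives
\begin{equation}\label{gamma}
\ev_\rho=\Omega_0^{-nj}\epsilon_\Phi,\qquad Z(\Phi)=\gamma(\rho_\fp^{-1})^{-1},
\end{equation}
where $\gamma$ is the local gamma factor at $0$ for $\mathbf e\circ\mathrm{Tr}$. For $M=F$ and $\chi$ ramified at every $v\mid\fp$, the same calculation gives
\begin{equation}\label{gamma0}
\ev_\chi=\gamma(\chi_\fp^{-1})^{-1}\textstyle\bigotimes_v\delta_{\chi,v}.
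\end{equation}
Gamma factors are invariant under induction, up to roots of unity which depend only on the fields \cite[\S3]{Ta}.

\subsection{The trivial character}
Put $\kappa_M=\N\fd^{-1/2}\prod_{w\mid\fp}(1-\N w^{-1})$ and $\log_\sigma=\log\circ\,\sigma$.

\begin{prop}\label{residue}
Let $S$ consist of the primes above $\fp$ and one further prime $w_0$. Put $\phi_w=\ord_w$ for $w\notin Q$. Then
$$P_S(1;\ev_1,\phi)=\pm(\N\fc-1)\,\kappa_M\det\big((\log_\sigma)_\sigma,(\phi_w)_{w\in V'\setminus w_0}\big),$$
the determinant being taken on a basis of $\Gamma'=\cO_{M,V'}^\times\cap M^\circ$. If the $\phi_w$ are defined modulo $p^m$, this holds modulo $p^{m-m_0}$, with $m_0$ depending only on $M$.
\end{prop}
\begin{proof}
Cup product with $c_\fp^{\ev_1}$ restricts to $\Gamma'$ and applies $\ev_1$. The cocycle $c_{w_0}^\times$ is the coboundary of $-1_{\cO_{w_0}}$, and $c_w^\phi$ has value $\phi$ at $0$. By the Leibniz rule and \eqref{dy}, the left side equals
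$$\pm(\N\fc-1)\Big(\ev_1[0]\cup\bigcup_{w\neq w_0}\phi_w\Big)\cap[\Gamma'].$$
Here $[0]\in H^n(\Gamma',\cM)$ is the class given by $W[-n]\simeq R\Hom(\cO_0,\cM)\to\cM$, where $\cO_0$ is the structure sheaf of the zero section. As $\Gamma'$ is free abelian, its cohomology with trivial torsion-free coefficients is torsion-free. So it suffices to show that $\ev_1[0]=\pm\kappa_M\bigcup_\sigma\log_\sigma$ over $\C_p$.

The functions $z_\sigma$ cut out the torsion points of the polydisc transversally. The polydisc is Stein, so the Koszul complex
$$0\to\mathcal R\,dz\to\bigoplus_\sigma z_\sigma^{-1}\mathcal R\,dz\to\dots\to\Big(\prod_\sigma z_\sigma^{-1}\Big)\mathcal R\,dz\to\prod_{t\text{ torsion}}\C_p\to0$$
is exact. The image of $[0]$ in $H^n(\Gamma',\mathcal R\,dz)$ is, up to sign, the iterated coboundary of the characteristic function of the origin. For a set $J$ of embeddings, consider the map
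$$\Big(\prod_{\sigma\in J}z_\sigma^{-1}\Big)f\,dz\longmapsto\int_{\mathcal X}\prod_{\sigma\in J}(Y_\sigma-\log x_\sigma)\prod_{\sigma\notin J}(\Omega_0x_\sigma)^{-1}\,d\mu_f .$$
Multiplication by $z_\sigma$ is dual to $-\Omega_0^{-1}\partial/\partial x_\sigma$. So these maps form a morphism of complexes to $\bigotimes_\sigma[\C_p\to\C_p\oplus\C_pY_\sigma]$, which is equivariant if $a$ acts by $Y_\sigma\mapsto Y_\sigma+\log_\sigma a$. The extension class of the target is $\pm\bigcup\log_\sigma$. In degree zero the morphism is $\N\fd^{1/2}\ev_1$, and on top cohomology it is $f\mapsto\mu_f(\mathcal X)$. If $f$ is $1$ at the origin and $0$ at the other torsion points, then $\mu_f$ is the Haar probability measure on locally constant functions. Hence $\mu_f(\mathcal X)=\prod_{w\mid\fp}(1-\N w^{-1})$.
\end{proof}

\section{Characters of finite order}\label{secfin}
\subsection{Deep families of primes}
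Let $N/K$ be a finite Galois extension with group $\Pi$. A \emph{deep family} for $N$ is a sequence of ordered sets $Q_m$, each of $r$ primes of $K$, which for large $m$ split completely in $NK(p^m)$. For each $\ell\in Q_m$ we choose a homomorphism $\log_\ell:K_\ell^\times\to\Z/p^m$ which is surjective on units. We also choose a prime of $N$ above $\ell$, and an element $\pi_\ell\in N^\times\otimes h_N^{-1}\Z$ with this prime as divisor.

The primes of $N$ above $Q_m$ are then indexed by a fixed free $\Pi$-set. At the prime with index $i$ we take
$$\phi_i=X_i\log_\ell+Y_i\,\ord_\ell,\qquad X_i,Y_i\in\Z_p .$$
If $H\subset\Pi$ and $\phi$ is $H$-invariant, we may regard $\phi$ as a tuple of homomorphisms for $M=N^H$.

Fix a non-principal ultrafilter on the integers $m$. Let $\KK$ be the field of bounded sequences in $\C_p$, modulo those tending to zero along the ultrafilter. Limits over $m$ are taken in $\KK$, so that a bounded loss of precision is harmless.

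Let $\KK[\Pi]^0$ be the augmentation ideal and put $\cV=\KK[\Pi]^0\oplus\KK[\Pi]^r$. We identify the first summand with $\cO_N^\times\otimes\KK$, and the basis of the second with the conjugates of the $\pi_\ell$. Since $\ell$ splits in $K(p^m)$, the logarithm of $\N_{N/K}\pi_\ell$ tends to zero. So
$$u\mapsto\Big(\sum_\sigma\log(\sigma^{-1}u)\sigma,\ (\phi_i(u))_i\Big)$$
defines in the limit an endomorphism $\bR$ of $\cV$. For a character $\chi$ of $H$ and $H$-invariant $\phi$, let $R_{H,\chi}$ be the determinant of $\bR$ on the $\chi$-eigenspace of $H$.

For $\rho=\chi\eta^s$ of weight $j>0$, consider
\begin{equation}\label{norm}
\lim_m\frac{P_S(\rho;\ev_\rho,\phi)}{w_M(\N\fc-\rho(\fc))\prod_{w\in S,\,w\nmid\fp}(1-\rho^{-1}(w))}.
\end{equation}
This is independent of $S$ by \eqref{euler}. The numerator is continuous at $s=0$, uniformly in $m$. If $\chi\neq1$, we can choose $S$ so that the denominator is non-zero at $s=0$, and we let $P_{H,\chi}$ be the limit of \eqref{norm} as $s\to0$. If $\chi=1$, we first multiply by $j$. Both $P_{H,\chi}$ and $R_{H,\chi}$ are multilinear forms in the pairs $(X_i,Y_i)$, with one pair for each $H$-orbit. Setting $\phi_i=\ord$ at all primes above $\ell$ removes $\ell$ from the family.

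Let $R_M$ be the determinant of the $\phi_i$ and all but one of the $\log_\sigma$, evaluated on fundamental units of $M$ and on elements whose divisors are the primes of $M$ above $Q_m$. It is a non-zero constant multiple of $R_{H,1}$. If $\pi_0\in M^\times\otimes\Q$ has divisor $w_0$, the determinant in Proposition \ref{residue} tends to $\pm h_M\log(\N_{M/K}\pi_0)R_M$. Also $j^{-1}(1-\eta^{-s}(w_0))\to\log\N_{M/K}\pi_0\neq0$. Hence
\begin{equation}\label{cnf}
P_{H,1}=\pm\,\kappa_M\,h_MR_M/w_M .
\end{equation}

\begin{prop}\label{artin}
Suppose that $\bigoplus_a\Ind_{H_a}^H\chi_a\cong\bigoplus_b\Ind_{H'_b}^H\chi'_b$. On $H$-invariant $\phi$ we have $\prod R_{H_a,\chi_a}=\prod R_{H'_b,\chi'_b}$, and $\prod P_{H_a,\chi_a}=\prod P_{H'_b,\chi'_b}$ up to a root of unity.
\end{prop}
\begin{proof}
The first claim is Frobenius reciprocity. For the second, fix $s>0$ and a set $S$ of primes of $M=N^H$ containing those above $p$ and those ramified in $N$. Choose $\tau$ with $\eta(\tau)\neq1$ in Lemma \ref{glob}. After multiplying by a fixed integer, $\phi$ extends to a homomorphism $G_M\to\Z/p^m$ which is trivial at $S$ and unramified outside $Q_m\cup T_m$.

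Form $P_{S\cup Q_m\cup T_m}$ for each of the characters $\chi_a\eta^s[\phi]$ and $\chi'_b\eta^s[\phi]$, with values in $\C_p[\Z/p^m]$. These elements have bounded denominators. Apply Proposition \ref{interp} and \eqref{gamma} at each character of $\Z/p^m$. We find that the two products agree, up to a fixed root of unity and the factors $w_M(\N\fc-\Psi(\fc))$ of the various fields.

Now send $[1]$ to $1+t$ and work modulo a fixed large power of $t$, which loses bounded precision. By \eqref{lead}, each factor is divisible by one power of $t$ for each prime above $Q_m$, and the corresponding coefficient is $P_{S\cup T_m}(\chi_a\eta^s;\ev,\phi)$. The total power of $t$ is the same on both sides. So are the products of the Euler factors at $T_m$, and these have bounded valuation because $\eta^s(\tau)$ is not a root of unity. This proves the identity for \eqref{norm}. The trivial character occurs equally often on both sides, so we may let $s\to0$.
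\end{proof}

\subsection{Irreducibility of regulators}
Set all $X_i=1$. Adding a prime to the family replaces $\bR$ by
$$\bR'=\begin{pmatrix}\bR&\bb\\ \bc&\mathbf d+Y'\end{pmatrix},$$
where $Y'$ is the diagonal matrix of new variables and $\bb,\bc,\mathbf d$ are constant $\Pi$-maps. We have no control over $\mathbf d$.

\begin{lemma}\label{ceb}
The pairs $(\bb,\bc)$ which occur include a product of additive groups spanning $\Hom_\Pi(\KK[\Pi],\cV)$ and $\Hom_\Pi(\cV,\KK[\Pi])$. In particular they are Zariski dense.
\end{lemma}
\begin{proof}
We use principal primes $(\pi)$ of $N$ of degree one. The class of $\pi$ modulo $p^mQ_m$ determines $\bb$. The power residue symbol at $\pi$, which is an element of $J=\Hom(\cO_{N,Q_m}^\times,\mu_{p^m})$, determines $\bc$.

Let $\beta$ be a unit modulo $p^mQ_m$ whose norm to $K$ is $1$ modulo $p^m$. Lift its Artin symbol to $g\in G_N$, which then fixes $K(p^m)$. Put $e=\#\mu_{p^\infty}(N)$. By Kummer theory, the image in $J$ of the commutator subgroup of $G_N$ contains $e^2J$. Apply the Cebotarev theorem to the product of $g^{e^2}$ and an element of this subgroup. We obtain primes with $\pi\equiv\beta^{e^2}$ and with any prescribed symbol in $e^2J$. Finally, the logarithms of the units of norm one in $N_\fp$ span $\C_p[\Pi]^0$.
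\end{proof}

\begin{prop}\label{irred}
Every deep family can be enlarged so that \emph{(i)} $\det\bR$ is not identically zero on $\Pi$-invariant $\phi$, and \emph{(ii)} for each abelian $A\subset\Pi$, the forms $R_{A,\chi}$ are irreducible and pairwise non-proportional.
\end{prop}
\begin{proof}
For the empty family, the kernel and cokernel of $\bR$ are isomorphic and embed in $\KK[\Pi]$. So we can add a prime for which $\bb\bc$ induces an isomorphism between them. Then $\det(\bR-\bb(\mathbf d+Y')^{-1}\bc)\neq0$ for large scalars $Y'$, which gives (i). Property (i) passes to any larger family, in particular to the union with the given one.

Now add one more prime. On the $\chi$-eigenspace of $A$,
$$\det\bR'=\det\bR\cdot\det(Y'+\mathbf d-\bc\bR^{-1}\bb).$$
Let $i$ be an old orbit and $i'$ a new one. The coefficient of the product of the new variables other than $Y_{i'}$ has the form $\det\bR\cdot(Y_{i'}-f)$, where
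$$\partial f/\partial Y_i=-(\bc\bR^{-1})_{i'i}(\bR^{-1}\bb)_{ii'}.$$
The two factors are non-zero linear forms in $\bc$ and $\bb$, and they involve different coordinates for different $\chi$. By Lemma \ref{ceb} we can make all these derivatives non-zero, and distinct for distinct $\chi$. The forms are then non-proportional. A factorisation of a multilinear form divides its pairs of variables into two sets, and $f$ is independent of $Y_i$ if $i$ and $i'$ lie in different sets. So all pairs lie in one set.
\end{proof}

\subsection{Elliptic units}
The factorisation will match the $P_{A,\chi}$ with the $R_{A,\chi}$ only up to a permutation. We need one case in which the permutation is known.

\begin{lemma}\label{anchor}
Let $\xi$ be a character of $\Pi$ which is ramified at $\fp$ and at a prime not dividing $6p$. There is a deep family for which $P_{\Pi,\xi}$ is not a non-zero multiple of $R_{\Pi,\xi'}$ for any $\xi'\neq1,\xi$.
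\end{lemma}
\begin{proof}
Let $\mathfrak f$ be the conductor of $\xi$. Enlarge $N$ to contain $K(\mathfrak f)$ and, for ideals $\fa$ representing the classes of $p$-power order $e$, the $e$-th roots of generators of $\fa^e$. Then, as in Lemma \ref{glob}, we may take $\log_\ell$ to be the local component of a homomorphism $G_K\to\Z/p^m$ ramified only at $\ell$.

Consider a family of two primes $\ell_1,\ell_2$, with homomorphisms $\phi_1,\phi_2$ of this kind. For $\xi'\neq1$, the $\xi'$-eigenspace of the units is spanned by an element $\varepsilon$, and $\log\varepsilon\neq0$ by Brumer's theorem \cite{Bru}. Complete it to a basis $\varepsilon,\pi_1,\pi_2$ of the eigenspace of $\cV$, with $\log\pi_i=0$ and $\ord_i\pi_j=\delta_{ij}$. Put $a_{ij}=\phi_i(\pi_j)$ and $c_i=\phi_i(\varepsilon)$.

For a multilinear form $f$ and $J\subset\{1,2\}$, let $f_J$ be its value with $\phi_i$ for $i\in J$ and $\ord_i$ for $i\notin J$. For $f=R_{\Pi,\xi'}$ we have
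\begin{equation}\label{conn}
(f_{12}f_\emptyset-f_1f_2)/f_\emptyset^2=-a_{12}a_{21}.
\end{equation}
By Lemma \ref{ceb} and its proof, we can choose $\ell_1$ with $c_1\neq0$, and then $\ell_2$ so that the numbers $a_{12}a_{21}$ are distinct for distinct $\xi'$. We can also arrange that $\phi_1(\ell_2)=\phi_2(\ell_1)=0$, since these are rational linear conditions on the trivial components of $\bb$ and $\bc$. It remains to prove \eqref{conn} for $f=P_{\Pi,\xi}$, with the $a_{ij}$ of $\xi$, under the assumption $f_\emptyset\neq0$.

For $M=K$, uniqueness shows that $12\cE_\fa=d\log\Theta$, where $\Theta$ is the usual elliptic function of \cite[II.2]{dS}. By the reciprocity law for its values, $P_{S\cup J}$ at the character $\Psi=\xi\prod_{i\in J}(1+t)^{\phi_i}$ is a multiple of $\sum_\sigma\Psi^{-1}(\sigma)\log\sigma\Theta_J$. Here $\Theta_J$ is the elliptic unit of level $\mathfrak f\prod_{i\in J}\ell_i$, and modulo $t$ the multiplier is independent of $J$. By \eqref{lead} and the norm relations, $f_J$ is therefore a fixed multiple of $(-1)^{\#J}\log\kappa_J$. Here $\kappa_J\in\cV$ is the limit of the $\xi$-components of the Kolyvagin derivatives of the $\Theta_J$.

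By \cite[\S2]{Ru}, the derivative has valuation zero outside $J$, and $\ord_i\kappa_J=\nu\,\phi_i(\kappa_{J\setminus i})$ for $i\in J$, with a universal sign $\nu$. Moreover $\phi_i(\kappa_J)=0$ for $i\in J$. Indeed, the derivative operator acts on the residue field at $\ell_i$ as $p^m(p^m-1)/2$. So $\kappa_J$ becomes a $p^m$-th power in the local extension cut out by $\phi_i$, and since $p$ is odd it is a norm from that extension.

Take $\varepsilon=\kappa_\emptyset$. These relations give $\kappa_i=\nu(c_i\pi_i-a_{ii}\varepsilon)$, and then
$$\kappa_{12}=y\,\varepsilon+(c_2a_{12}-c_1a_{22})\pi_1+(c_1a_{21}-c_2a_{11})\pi_2 .$$
From $\phi_1(\kappa_{12})=0$ we get $y=a_{11}a_{22}-a_{12}a_{21}$, and \eqref{conn} follows. In deriving the formula for $\kappa_2$ we used $c_2\neq0$, which we may also require in the choice of $\ell_2$.
\end{proof}

\subsection{Proportionality}
Let $\widetilde F$ be the Galois closure of $F/K$.

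\begin{theorem}\label{prop}
Let $\chi\neq1$ be a character of $G_F$ of finite order. There are a finite Galois extension $N/K$ inside $\widetilde F^{\mathrm{ab}}$ and a constant $c\in\KK$ such that $P_{H,\chi}=c\,R_{H,\chi}$ for every deep family for $N$, where $H=\Gal(N/F)$.
\end{theorem}
\begin{proof}
Let $N_0$ be the Galois closure over $K$ of the field of $\chi$, and $e$ an even multiple of the order of $\chi$. Choose a character $\xi$ of $G_K$ of order $e$, ramified at $\fp$, and totally ramified at a large prime which is unramified in $N_0$. A suitable Dirichlet character will do. Let $N$ be the composite of $N_0$ and the field of $\xi$. Then $\Pi=\Gal(N_0/K)\times C$, where $\xi$ is faithful on the cyclic group $C$ and $\chi$ is trivial on it.

Any two families lie in a common one. So we may assume that the family contains that of Lemma \ref{anchor} and satisfies Proposition \ref{irred}. Write $\doteq$ for equality up to a non-zero constant. For abelian $A\subset\Pi$, Proposition \ref{artin} and \eqref{cnf} give
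$$\prod_{\alpha\in\widehat A}P_{A,\alpha}\doteq P_{1,1}\doteq R_{1,1}=\prod_{\alpha\in\widehat A}R_{A,\alpha}.$$
By unique factorisation, $P_{A,\alpha}\doteq R_{A,\alpha^*}$ for a permutation $\alpha\mapsto\alpha^*$ of $\widehat A$. By Proposition \ref{artin} these permutations commute with restriction to subgroups, and $1^*=1$ by \eqref{cnf}. Restricting to cyclic subgroups, we see that $\alpha(g)=\beta(g)$ implies $\alpha^*(g)=\beta^*(g)$. In particular $\alpha^*$ is a power of $\alpha$.

Define $a\in(\Z/e)^\times$ by $(\xi|_C)^*=\xi^a|_C$. Then $(\xi|_A)^*=\xi^a|_A$ for all abelian $A\supset C$. Suppose also that $A\subset H$. Given $g\in A$, choose $g'\in C$ with $\xi(gg')=\chi(g)=\chi(gg')$. Then
$$(\chi|_A)^*(g)=(\chi|_A)^*(gg')=\xi^a(gg')=\chi^a(g).$$
By Artin's induction theorem, a multiple of the trivial character of $H$ is an integral combination of the $\Ind_A^H1$ with $A/C$ cyclic, and the same holds for $\Pi$. These groups $A$ are abelian. Twisting by $\chi$ and $\xi$, and using Propositions \ref{artin} and \ref{irred}(i), we obtain
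$$P_{H,\chi}\doteq R_{H,\chi^a},\qquad P_{\Pi,\xi}\doteq R_{\Pi,\xi^a}.$$
Lemma \ref{anchor} now gives $a=1$.
\end{proof}

\section{Specialisations of local Iwasawa modules}
Let $B$ be the pro-$p$ completion of $k^\times$, and $\theta$ a character of $G_k$ of finite order. Put $\Lambda_k=\cO_k[\theta][[B]]$, and let $\Psi$ be the product of $\theta$ and the tautological character. Away from the points where $\Psi$ is trivial or cyclotomic, $H^1(k,\Lambda_k(\Psi))$ is locally free of rank $[k:\Q_p]$ and commutes with base change. Choose $[k:\Q_p]$ independent classes $e_i$ in it.

We call a specialisation $\chi$ of $\Psi$ \emph{admissible} if it is ramified and of finite order, and the $e_i$ specialise to a basis. In that case we write $X(\chi)$ for the coordinates of $\delta_\chi$, scaled to be integral. When $p$ is inert, the next result says that the line spanned by $\delta_\chi$ varies transcendentally with $\chi$.

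\begin{theorem}\label{dense}
Let $\cO'$ be a finite extension of $W[\theta]$. A homogeneous polynomial $g$ over $\cO'[[B]]$ which vanishes at $(\chi,X(\chi))$ for every admissible $\chi$ is zero.
\end{theorem}
\begin{proof}
For $k=\Q_p$ this is the density of the characters of finite order. Suppose that $k$ is quadratic and $g\neq0$. The claim does not depend on the $e_i$, and by twisting we may assume that $\theta$ has order prime to $p$. The set of points is Galois stable, and each is defined over a totally ramified extension of $k(\theta)$. Taking a norm to $W$, and expanding in a topological basis of $W$, we may assume that $g$ has coefficients in $\Lambda_k$. We may also assume that $g$ has degree at least two and non-zero discriminant, and that it vanishes identically at the inadmissible characters of finite order.

Use the cyclotomic character to write $B=B_0\times(1+p\Z_p)$ and $\Lambda_k=A[[T]]$, where $A=\cO_k[\theta][[B_0]]$. Let $\bD$ be the $(\varphi,\Gamma)$-module of the resulting character $G_k\to A^\times$. The two embeddings of $k$ give a decomposition $\bD=\bD_0\oplus\bD_1$, which is preserved by $\Gamma$ and interchanged by $\varphi$. The index $0$ belongs to the identity embedding. By Fontaine's theorem, the $e_l$ are elements of $\bD^{\psi=1}$ fixed by $\mu_{p-1}\subset\Gamma$. The $\mu_{p-1}$-invariants of $\bD_i^{\psi=0}$ are free of rank one over $\varprojlim(A/\mathfrak m^a)((T))$, compatibly with base change \cite{Co2,Nak}. Let $f_{i,l}$ be the coordinate of the $i$-th component of $(1-\varphi)e_l$. We claim that
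\begin{equation}\label{branch}
g(f_{i,2},-f_{i,1})=0\qquad(i=0,1).
\end{equation}

It suffices to check this at each point of finite order of $A$, giving a character $\chi_0$. There $\bD^{\psi=1}$ is overconvergent \cite{CC}, and the freeness statement holds over the overconvergent ring \cite[V.1]{Co2}. So we may take the $f_{i,l}$ to be bounded analytic functions on an annulus $r\leq|T|<1$. By the reciprocity law of Cherbonnier and Colmez \cite[IV.2.1]{CC}, for large $a$ the dual exponential of $x\in\bD^{\psi=1}$ over $k(\mu_{p^a})$ is the constant term of $p^{-a}\varphi^{-a}x$.

Let $\varepsilon$ be a character of $1+p\Z_p$ of conductor $p^a$. The constant term of $\varphi^{-a}(\varphi x)$ is defined over $k(\mu_{p^{a-1}})$, and so has no $\varepsilon$-component. Thus the dual exponential at $\chi=\chi_0\varepsilon$ depends only on $(1-\varphi)x$. Its component $\exp^*_1$ depends only on the component of $(1-\varphi)x$ in $\bD_i$, where $i\equiv1+a\pmod2$. By continuity and $\Gamma$-equivariance, $\exp_1^*$ kills the specialisation of $f_{i,2}e_1-f_{i,1}e_2$.

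Now $\exp^*$ is bijective on $H^1(k,\chi)$. It sends $\delta_\chi$ to the derivative of $-\sum\chi^{-1}(\sigma)\log\sigma u$, up to sign, and this is $k$-linear. So $\delta_\chi$ spans the kernel of $\exp^*_1$. Hence $g(f_{i,2},-f_{i,1})$ vanishes at all $\varepsilon$ of large conductor $p^a$ with $a\equiv i+1$. A non-zero bounded function over a discretely valued field has finitely many zeros in the annulus, so \eqref{branch} follows.

We next specialise to crystalline characters. Let $V$ be a crystalline character of $G_k$ with Hodge--Tate weights $0$ and $h$, the cyclotomic character having weight $1$. Suppose that $j\geq0$ and $h\geq2j+3$, and that $V(-j)$ is a specialisation of $\Psi$ at which $e_1,e_2$ form a basis. Such points are Zariski dense: the two weights range over the part of a lattice coset in an open cone, and unramified twists are allowed.

On the cyclotomic line through this point, $1-\varphi$ is identified with Perrin-Riou's regulator $\mathcal L$. It takes values in the analytic $D_{\mathrm{cris}}(V)$-valued functions on the open disc, and has non-zero determinant \cite{Ber}. So its components $\mathcal L_0,\mathcal L_1$ are independent linear forms, and by \eqref{branch} both divide $g$ over the field of meromorphic functions. By \cite[Theorem B.5]{LZ}, the value of $\mathcal L$ at our point is
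$$j!\,(1-\Phi)(1-p^{-1}\Phi^{-1})^{-1}\exp^*=j!\,\frac{(1-p^{-1})+((p\beta)^{-1}-1)\Phi}{1-(p^2\beta)^{-1}}\,\exp^*.$$
Here $\Phi=p^j\varphi$, and $\beta=\Phi^2$ is a scalar of valuation $2j-h\leq-3$. The image of $\exp^*$ is $\mathrm{Fil}^0$, which is one of the two components, and $\Phi$ carries it to the other. So $\mathcal L_0$ and $\mathcal L_1$ both specialise to non-zero multiples of $\exp^*$.

By Gauss's lemma in the local ring of the disc, $\mathcal L_0\mathcal L_1$ divides $g$ there. Hence the discriminant of $g$ vanishes at our point. Since such points are dense, this is a contradiction.
\end{proof}

\section{Bounding Selmer groups}
For a character $\theta$ of $G_F$ of any finite order, put $\Lambda_\theta=W[\theta][[G]]$, and let $\Psi$ be the product of $\theta$ and the tautological character of $G$. We take $S$ to contain the primes above $p$, the ramified primes, and some prime not above $p$. We abbreviate $P_S(\Psi;\lambda,\phi)$ to $P(\lambda,\phi)$.

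\subsection{Derived determinants}
Keep the notation of section \ref{secdet}. Let $Q$ be a set of primes outside $S\cup\{\fc\}$ at which $\Psi$ is trivial. Allowing arbitrary valuations at $Q$ gives a complex $\cC^Q$, with a triangle $\cC\to\cC^Q\to R^Q[-1]$. It is represented by $d$ with one further column for each prime of $Q$. Homomorphisms $\phi_w:F_w^\times\to R$ give further rows, by cup product. Let $D(\lambda,\phi)$ be the determinant of the resulting square matrix, with signs chosen so that $\phi_w=\ord_w$ removes $w$. Enlarging $S$ again introduces Euler factors.

Suppose that $\chi$ has finite order, is ramified at every $v\mid\fp$, and is non-trivial at every prime of $S$. After inverting $p$, the complex $\cC^Q$ for $\chi$ has no $H^2$, and its $H^1$ is the $\chi$-eigenspace of the $Q$-units. The classes $\delta_{\chi,v}$ act on this space as the logarithms, up to sign. So for every deep family
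\begin{equation}\label{DR}
\lim_mD(\delta_\chi,\phi)=c'\,R_{H,\chi}(\phi),
\end{equation}
with $c'\neq0$ independent of the family.

A \emph{Kolyvagin datum} $\bx=(\bx_m)$ is a sequence of sets of $r$ primes of $F$, with homomorphisms to $\Z/p^m$ which are surjective on units. We require that the primes lie above distinct primes of $K$, forming a deep family for every finite Galois extension of $K$ inside $\widetilde F^{\mathrm{ab}}$. Then $P(\lambda,\bx_m)$ and $D(\lambda,\bx_m)$ are defined modulo ideals of the Iwasawa algebra which tend to zero.

\begin{prop}\label{cross}
For every $\lambda$ and every Kolyvagin datum,
$$P(\lambda,\bx_m)D(\lambda)-P(\lambda)D(\lambda,\bx_m)\longrightarrow0\quad\text{in }\Lambda_\theta .$$
\end{prop}
\begin{proof}
It suffices to prove this along a subsequence. For $v\mid\fp$ choose classes $e_{v,i}$ as in the last section, which remain independent over $\Lambda_\theta$. Multiplication by a non-zero element of $\Lambda_\theta$ is a closed embedding. So we may take $\lambda_v=\sum_iX_{v,i}e_{v,i}$, with the $X_{v,i}$ variables.

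Let $\mathcal B$ be the pro-$p$ completion of $F_\fp^\times$. Since $\mu_p\not\subset F$, Lemma \ref{glob} gives homomorphisms $G_F\to\mathcal B/p^\nu$ which extend the projection on $F_\fp^\times$ and are unramified outside $S\cup T_\nu$. We may suppose that $\#T_\nu$ is constant, and that the Frobenius elements of $T_\nu$ tend to an element $\tau$ with $\Psi(\tau)\neq1$. Twist $\Psi$ by this homomorphism and replace $S$ by $S\cup T_\nu$. The expression in the statement becomes a polynomial over a quotient of $\Lambda_\theta[\mathcal B/p^\nu]$. We lift it to a multihomogeneous polynomial $\Delta_{\nu,m}$ over $\Lambda_\theta[[\mathcal B]]$.

The map $\mathcal B\to G\times\mathcal B$ is a split injection. So $\Lambda_\theta[[\mathcal B]]$ is the completed tensor product of $\Lambda_\theta$ and the $n$ local algebras $\Lambda_k$. Enumerate as $y_1,y_2,\dots$ its points of finite order which are admissible at every $v$, each equipped with the coordinates $X(\chi_v)$. By Theorem \ref{dense}, applied to one factor at a time, no non-zero multihomogeneous polynomial vanishes at all the $y_i$.

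If $y_i$ factors through $\mathcal B/p^\nu$, it gives a global character $\chi$ of finite order, and we claim that $\Delta_{\nu,m}(y_i)\to0$ as $m\to\infty$. If $\chi$ is trivial at some prime of $S\cup T_\nu$, both values of $P$ vanish by \eqref{euler}. Otherwise \eqref{gamma0}, Theorem \ref{prop} and \eqref{DR} show that the limit along every ultrafilter is zero.

Hence, if $m(\nu)$ grows fast enough, $\Delta_{\nu,m(\nu)}(y_i)\to0$ for each $i$. The polynomials of the given degree whose values at $y_1,\dots,y_a$ are divisible by $p^a$ form a decreasing sequence of submodules with zero intersection. By Chevalley's lemma, $\Delta_{\nu,m(\nu)}\to0$. Now specialise $\mathcal B$ to $1$. We obtain the expression in the statement, multiplied by a unit and by Euler factors tending to $(1-\Psi(\tau)^{-1})^{2\#T_\nu}\neq0$.
\end{proof}

In the next lemma, $R$ is $\Lambda_\theta$ or a local factor of $\Lambda$. Each $\lambda_v$ is a combination, with coefficients in a polynomial ring $R[X]$, of classes defined over the corresponding compact Iwasawa algebra.

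\begin{lemma}\label{koly}
Let $R[X]\to\kappa$ be a homomorphism to a field. Suppose that over $\kappa$,
\begin{itemize}
\item[(a)] the character $\Psi$ is neither trivial nor cyclotomic on $G_{\widetilde F}$;
\item[(b)] $\Psi(\fc)\neq\N\fc$, and $\Psi_w\neq1$ for all $w\in S$;
\item[(c)] each $\lambda_v$ is non-zero.
\end{itemize}
Then there is a Kolyvagin datum for which $D(\lambda,\bx_m)$ converges to an element $D(\lambda,\bx)$ with non-zero image in $\kappa$.
\end{lemma}
\begin{proof}
Let $\mathbf A$ be the matrix defining $D(\lambda)$, and $r$ its corank over $\kappa$. We use continuous cochains with values in finitely generated submodules of $\kappa$. By (b), the kernel of $\mathbf A$ is a subspace of $H^1(\cO_{F,S},\kappa(\Psi^{-1})(1))$. By (b), (c) and Poitou--Tate duality, the dual of its cokernel is a subspace of $H^1(\cO_{F,S},\kappa(\Psi))$. It consists of the classes which lie in $\kappa\lambda_v$ at each $v\mid\fp$ and vanish at the rest of $S$.

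By (a) and inflation-restriction, both subspaces embed in $\Hom(G_{\widetilde F^{\mathrm{ab}}},\kappa)$. A group is not the union of two proper subgroups. So we can choose inductively $g_1,\dots,g_r\in G_{\widetilde F^{\mathrm{ab}}}$ such that evaluation at the $g_i$ is bijective on both subspaces. Take primes of degree one whose Frobenius elements tend to the $g_i$, with homomorphisms given on units by the power residue symbols.

By compactness we may pass to a subsequence for which the matrices converge, to
$$\begin{pmatrix}\mathbf A&\bb\\ \bc&*\end{pmatrix}.$$
On $\cC$ the new rows are evaluation at the Frobenius elements, so $\bc$ induces evaluation at the $g_i$ on $\ker\mathbf A$. Allowing a valuation at a prime is dual to evaluating at its Frobenius element, so the transpose of $\bb$ induces evaluation at the $g_i$ on the dual of the cokernel, up to sign. The matrix is therefore invertible over $\kappa$, whatever the last block may be.
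\end{proof}

\subsection{Integrality}
Fix a basis $\bz_0$ of the determinant over $\Lambda_\theta$, compatibly for all $S$. Note that $w_F$ is prime to $p$.

\begin{prop}\label{integral}
There is an element $u_\theta\in\Lambda_\theta$, independent of $S$ and $\fc$, such that for every $\lambda$ and every Kolyvagin datum
\begin{equation}\label{PuD}
P(\lambda)=w_Fu_\theta D(\lambda),\qquad P(\lambda,\bx_m)-w_Fu_\theta D(\lambda,\bx_m)\to0 .
\end{equation}
The element $u_\theta\bz_0$ satisfies the interpolation formula of Theorem \ref{thm1}.
\end{prop}
\begin{proof}
Let $\mathfrak P$ be a prime of $\Lambda_\theta$ of height at most one at which (b) holds. The decomposition groups above $p$ have rank at least two in $G$. So (a) holds at $\mathfrak P$, and we can choose the $e_{v,i}$ to be a basis there. Put $\lambda_v=X_{v,1}e_{v,1}+X_{v,2}e_{v,2}$ if $p$ is inert, and $\lambda_v=e_{v,1}$ if $p$ splits. Then (c) holds at every prime of height at most one of the factorial ring $(\Lambda_\theta)_{\mathfrak P}[X]$.

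By Proposition \ref{interp} in weight at least $3$, where the Euler product converges, $P(\lambda)\neq0$. Submodules of finitely generated modules are closed, so Proposition \ref{cross} shows that $D(\lambda)$ divides $P(\lambda)D(\lambda,\bx)$ for every convergent datum. By Lemma \ref{koly} the elements $D(\lambda,\bx)$ have no common factor. Hence $D(\lambda)$ divides $P(\lambda)$. As they have the same degree, the quotient lies in $(\Lambda_\theta)_{\mathfrak P}$.

Taking $\mathfrak P=0$ defines $u_\theta$ in the fraction field. By \eqref{Ddef} and Proposition \ref{interp}, $u_\theta\bz_0$ satisfies the interpolation formula outside a hypersurface. So $u_\theta$ does not depend on $S$ or $\fc$.

Given $\mathfrak P$ of height one, we have $\Psi_w\not\equiv1$ for $w\mid p$. The same holds when $w\nmid p$ and $\theta$ ramifies at $w$: use inertia if $p\notin\mathfrak P$, and Frobenius if $p\in\mathfrak P$. We can therefore choose $S$ and $\fc$ so that (b) holds at $\mathfrak P$. Hence $u_\theta\in\Lambda_\theta$, and \eqref{PuD} follows from Proposition \ref{cross} and multilinearity.

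Finally, a Hecke character of weight $j\geq1$ is neither trivial nor cyclotomic at $v\mid\fp$, as one sees from its Hodge--Tate weights and from $|\rho_v(p)|=q^{j/2}$. So a non-zero multiple of $\delta_{\rho,v}$ lifts to the Iwasawa algebra, after extending scalars. The interpolation formula thus holds for all $\rho$.
\end{proof}

\subsection{The class number formula}

\begin{prop}\label{unit}
The element $u_\theta$ is a unit.
\end{prop}
\begin{proof}
Let $M_1\subset M_2$ be consecutive layers, far up in the cyclotomic $\Z_p$-extension of the field of $\theta$. We may assume that the primes above $p$ ramify in $M_2/M_1$, that the other primes above $S$ are inert, and that $M_2\not\subset M_1\widetilde F$. Let $f$ be the product of the residue degrees in $M_2/M_1$ of the primes above $S$. Let $\Xi$ be the set of characters of $\Gal(M_2/F)$ which are non-trivial on $\Gal(M_2/M_1)$.

Each $\chi\in\Xi$ is a specialisation of some $\Lambda_{\theta^i}$, and we take $i=1$ for at least one $\chi$. Let $u(\chi)$ be the value of $u_{\theta^i}$ there. These values are integral, so it suffices to prove that their product is a unit. We write $\sim$ for equality of absolute values.

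By Theorem \ref{prop} and \eqref{DR}, the limits of $P(\delta_\chi,\phi)$ and $D(\delta_\chi,\phi)$ are in a fixed ratio for all families which are deep for a large enough field. By Lemma \ref{koly} at the point $(\chi,\delta_\chi)$ and \eqref{PuD}, this ratio is $w_Fu(\chi)$. By Proposition \ref{irred}(i) we can choose a family and a tuple $\phi$ for which all the regulators are non-zero. Put
$$\mathcal H=\frac{h_{M_2}R_{M_2}/w_{M_2}}{h_{M_1}R_{M_1}/w_{M_1}}.$$

We first treat the analytic side. By Proposition \ref{artin} and \eqref{cnf}, we have $\prod_\Xi P_{H,\chi}\sim(\N\fd_2/\N\fd_1)^{-1/2}\mathcal H$, where $\fd_i$ is the different of $M_{i,\fp}/k$. By invariance under induction, $\prod_\Xi\gamma(\chi_\fp^{-1})\sim(\N\fd_2/\N\fd_1)^{1/2}$, and the product over $\Xi$ of the Euler factors in \eqref{norm} is $f$. With \eqref{gamma0} this gives
\begin{equation}\label{anal}
\prod_{\chi\in\Xi}\frac{\lim P(\delta_\chi,\phi)}{\N\fc-\chi(\fc)}\sim f\mathcal H .
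\end{equation}

For the algebraic side, let $T$ be a Galois stable lattice in $\bigoplus_\Xi\chi^{-1}$. Let $\Reg(T)$ be the determinant of $\bR$ on $(\cV\otimes T)^H$, computed with the following bases. On the units we use a basis of $\det^{-1}R\Gamma(\cO_{F,S},T(1))$. On the target of the logarithms we use the lattice $(\Z[\Pi]\otimes T)^H\cong T^n$. On the remaining summand we use the same basis in source and target. By Tate's Euler characteristic formula, passing to a sublattice scales the first two bases by the same factor. So $\Reg(T)$ is independent of $T$, up to a unit. For the direct sum of the rank one lattices it is the left side of \eqref{anal} with $D$ in place of $P$.

Now take $T=\ker(\Z_p[\Gal(M_2/F)]\to\Z_p[\Gal(M_1/F)])$. Its cohomology is the fibre of corestriction from $M_2$ to $M_1$. The group $H^1(\cO_{M_i,S},\Z_p(1))$ is the completed group of $S$-units. The group $H^2$ is an extension of the degree zero divisors on $S$ by the $p$-part of the $S$-class group. So $\det^{-1}R\Gamma$ for $M_i$ is generated by $h_{M_i}/w_{M_i}$ times the product of three terms: the wedge of the fundamental units, the wedge of elements whose divisors are the primes above $S$, and a dual basis for the free quotient of $H^2$.

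Corestriction has determinant $f$ on the divisors, and is bijective on the free quotient of $H^2$. On the lattices of vectors with sum zero which receive the logarithms, it is surjective with kernel $T^n$. Hence $\Reg(T)\sim f\mathcal H$. Comparing with \eqref{anal}, we get $\prod_\Xi u(\chi)\sim1$.
\end{proof}

\subsection{Proofs of the main theorems}
\begin{proof}[Proof of Theorem \ref{thm1}]
We may add a prime to $S$, since this multiplies both sides by the same non-zero Euler factor. Write $\Gal(F'_\infty/F)=\Delta\times G$ with $\Delta$ finite. Then $\Lambda\subset\prod_\theta\Lambda_\theta\subset\Lambda[1/p]$, where $\theta$ runs over the characters of $\Delta$ up to conjugacy. Choose a basis $\bz_0$ over $\Lambda$. Propositions \ref{integral} and \ref{unit} give a unit $u=(u_\theta)$ of the product such that $u\bz_0$ has the required values. The characters with non-zero $L$-value are dense, so these values determine $u$.

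It remains to show that $u\in\Lambda$, for it is then a unit of $\Lambda$. The ring $\Lambda/p$ has no embedded primes, so it suffices to localise at a minimal prime $\mathfrak P$ over $p$. Conditions (a) and (b) hold at $\mathfrak P$, and we can choose $\lambda$ satisfying (c). Lemma \ref{koly} gives a datum with $D(\lambda,\bx)\notin\mathfrak P$. By \eqref{PuD}, the element $w_FuD(\lambda,\bx)$ is the limit of the $P(\lambda,\bx_m)$, so it lies in $\Lambda$. Hence $u\in\Lambda_{\mathfrak P}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We localise at a prime of height one. The $\theta$-part of the inverse limit of the divisors supported on $S$ is pseudo-null. So $H^1(\cO_{F,S},\mathbb T)$ and $H^2(\cO_{F,S},\mathbb T)$ become the limits $\overline E$ and $\overline A$ of the global units and the class groups. Likewise $H^1(F_v,\Lambda_\theta(\Psi))$ becomes the dual of $U_v$, so that $\langle\bz,\lambda\rangle$ is defined. By \eqref{Ddef} it is, up to a unit, the determinant of a square matrix whose cokernel $Y$ lies in an exact sequence
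$$\overline E\xrightarrow{\ \lambda\ }\Lambda_\theta^n\to Y\to\overline A\to0 .$$
Class field theory gives the same sequence with $X_\lambda$ in place of $Y$. This proves the equality, and the non-vanishing follows from Theorem \ref{thm1}.

If $p$ splits in $K$, then $\Omega_0\in W^\times$ and the distributions $\mu_f$ attached to integral forms are measures. So we may take $\lambda_v=\ev_\Psi\circ\Col$. This is Coleman's map, whose kernel and cokernel are pseudo-null \cite[I.3]{dS}. Thus $X$ is pseudo-isomorphic to $X_\lambda$. By \eqref{gamma}, the value of $\langle\bz,\lambda\rangle$ at $\rho$ is
$$(j-1)!^{\,n}\,\gamma(\rho_\fp^{-1})^{-1}\,\frac{L_S(\rho^{-1},0)}{(\Omega_0\Omega)^{nj}}.$$
Up to a unit of $\Lambda_\theta$, this is the interpolation formula which characterises the Katz $p$-adic $L$-function \cite{Katz,KS1}.
\end{proof}

\end{document}
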